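\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\shin}{\mathscr{S}^*}
\newcommand{\Splus}{\mathbb{S}_{k+\frac12}}
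\newcommand{\Hcusp}{H_{2-2k}^{\mathrm{cusp}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Cycle integrals of a single discriminant]{Cycle integrals of almost any single discriminant determine a cusp form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F37, 11F11, 11F67}
\keywords{Cycle integrals, Shintani lift, hyperbolic Poincar\'e series, harmonic weak Maass forms, R\'edei matrices}

\begin{abstract}
We prove that, for almost all real quadratic fields, the cycle integrals attached to that one field determine every cusp form of a given weight on $\SL_2(\Z)$. Equivalently, the hyperbolic Poincar\'e series of a single discriminant span the space of cusp forms. As a consequence, one discriminant suffices to decide whether a harmonic weak Maass form is weakly holomorphic. We also show that, outside one set of fields of density zero, every Hecke eigenform of every weight has a non-zero central $L$-value twisted by some genus character.
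\end{abstract}

\maketitle

\section{Introduction and statement of results}

Closed geodesics on the modular surface connect modular forms with real quadratic fields. Shintani \cite{Shintani} integrated cusp forms along them to reverse the correspondence of Shimura \cite{Shimura}, and through the formulas of Kohnen and Zagier \cite{Kohnen85, KZ81} these integrals govern central values of twisted $L$-functions. Let $\QQ_D$ be the set of integral binary quadratic forms of non-square discriminant $D>0$, and let $C_Q$ be the oriented closed geodesic of $Q\in\QQ_D$. The \emph{cycle integral} of a form $f$ of weight $2k$ on $\SL_2(\Z)$, where $k\geq2$, is
\[
\CC(f;Q):=\int_{C_Q}f(z)Q(z,1)^{k-1}\,dz .
\]
If $D=\delta\delta'$ is a product of two fundamental discriminants (we allow $1$) and $\chi_\delta$ is the associated genus character, then we write
\[
\Tr_\delta(f;D):=\sum_{Q\in\QQ_D/\SL_2(\Z)}\chi_\delta(Q)\,\CC(f;Q).
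\]
For $(-1)^k\delta>0$ this is the $|\delta'|$th coefficient of the Shintani lift $\shin_\delta(f)$.

Bringmann, Guerzhoy, and Kane \cite{BGK} extended these lifts from the space $S_{2k}$ of cusp forms to the space $S_{2k}^!$ of weakly holomorphic forms without constant term. Let $\Hcusp$ be the space of harmonic weak Maass forms $\cM$ of weight $2-2k$ whose shadow $\xi_{2-2k}(\cM)$ is cuspidal, and put $\DD:=\frac1{2\pi i}\frac{\partial}{\partial z}$. Their main identity reads
\begin{equation}\label{eqn:BGK}
\CC\left(\xi_{2-2k}(\cM);Q\right)=-\frac{(4\pi)^{2k-1}}{(2k-2)!}\,\overline{\CC\left(\DD^{2k-1}(\cM);Q\right)} .
\end{equation}
In particular the cycle integrals of $\DD^{2k-1}(\cM)$ vanish if $\cM$ is weakly holomorphic.

This raises the question of how much a form's cycle integrals know about it. Katok \cite{Katok} proved that the cycle integrals of all discriminants together determine a cusp form. The arithmetic question concerns the finitely many geodesics of one real quadratic field. Equidistribution does not answer it, since it only says that the integrals are small on average compared with the lengths. Even for one Hecke eigenform, the question is a non-vanishing problem for central values of class group twists \cite{Popa}. Motivated by a question of Michel, Constantinescu and Nordentoft \cite{CN} showed that almost all cycle integrals are non-zero when the geodesics are ordered by length, an ordering which does not reach typical fields. In the ordering by discriminant, Kohnen \cite{Kohnen99} obtained a positive proportion of non-vanishing twists for Ramanujan's $\Delta$. More recently, Jin \cite{Jin} proved that certain explicit twists are non-zero for all eigenforms of level one, Wang \cite{Wang} obtained positive proportions in levels $2$ and $6$, and Goldfeld's conjecture was established for elliptic curves in \cite{OpenAI} (see also \cite{BT}). To determine an arbitrary cusp form one must also exclude cancellation between eigenforms, which Goldfeld's conjecture does not do.

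We say that a statement holds for \emph{almost all} $D$ if it fails for only $o(X)$ of the positive fundamental discriminants $D\leq X$. Our main result is that almost every field suffices on its own.

\begin{theorem}\label{thm:main}
Let $k\geq2$. For almost all $D$, the map
\[
S_{2k}\longrightarrow\C^{\QQ_D/\SL_2(\Z)},\qquad f\longmapsto\left(\CC(f;Q)\right)_Q
\]
is injective. More precisely, for almost all $D$ the only $f\in S_{2k}$ with $\Tr_\delta(f;D)=0$ for all factorizations $D=\delta\delta'$ with $(-1)^k\delta>0$ is $f=0$.
\end{theorem}

This sharpens Katok's theorem for the modular group, and it gives a converse to the vanishing statement of \cite{BGK} which involves only one discriminant.

\begin{corollary}\label{cor:main}
Let $k\geq 2$. The following hold for almost all $D$.
\begin{enumerate}
\item The hyperbolic Poincar\'e series $\sum_{Q'\sim Q}Q'(z,1)^{-k}$ with $Q\in\QQ_D$ span $S_{2k}$.
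\item A form $\cM\in\Hcusp$ is weakly holomorphic if and only if $\CC(\DD^{2k-1}(\cM);Q)=0$ for all $Q\in\QQ_D$.
\item If $f\in S_{2k}^!$ and $\CC(f;Q)=0$ for all $Q\in\QQ_D$, then all Shintani lifts $\shin_\delta(f)$ vanish.
\end{enumerate}
\end{corollary}

The exceptional set in Theorem \ref{thm:main} has to depend on $k$, because class numbers are finite. For eigenforms, one exceptional set serves all weights.

\begin{theorem}\label{thm:uniform}
Almost all $D$ have the following property. For every $k$ and every Hecke eigenform $f\in S_{2k}$ there is a factorization $D=\delta\delta'$ with
\[
L(f\otimes\chi_\delta,k)\,L(f\otimes\chi_{\delta'},k)\neq0 ,
\]
and $\CC(f;Q)\neq0$ for some $Q\in\QQ_D$.
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item The product in Theorem \ref{thm:uniform} is the central value of the $L$-function of $f$ over $\Q(\sqrt D)$, twisted by a genus character.
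\item If $\dim S_{2k}\geq2$, then the second assertion of Theorem \ref{thm:main} fails for every prime $D$, so ``almost all'' cannot be replaced there by ``all but finitely many''. We obtain no explicit rate for the exceptional sets, and we treat only level one.
\item The proof is $2$-adic. A trace of an eigenform is a product of two half-integral weight coefficients. Dividing a coefficient by $2$ for each prime in its index gives a vector in a fixed lattice, whose class modulo $2$ depends only on the quadratic residue symbols among these primes. We then split $D$ in many ways, so that the small factors give a basis of the lattice and the large factors give units in a Hecke algebra.
\item Several ideas come from earlier work. Reduction modulo $2$ in Kohnen's plus space is the method of Jin \cite{Jin}. The contraction rule in Proposition \ref{prop:rules} (2) originates, for elliptic curves, in \cite{OpenAI} and \cite{BT}. Wang \cite{Wang} proved $\F_2$-valued analogues of all three rules of that proposition for the eta multiplier, and we use his transfer lemma and one of his determinant computations. We need rules with values in the whole Hecke module, where the third rule produces Hecke operators rather than zero, and we derive them from an exact identity (Proposition \ref{prop:exact}). The interpolation of coefficients on the Galois group follows Serre and Bella\"iche \cite{Bellaiche}.
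\end{enumerate}
\end{remarks}

In Section \ref{sec:galois} we interpolate Fourier coefficients by functions on the Galois group and prove the exact identity. Section \ref{sec:graphs} describes half-integral weight coefficients in terms of quadratic residue symbols. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:main}, and Theorem \ref{thm:uniform} in Section \ref{sec:uniform}.

\section{Fourier coefficients and Galois representations}\label{sec:galois}

We write $F[n]$ for the coefficient of $q^n$ in $F$, where $q:=e^{2\pi iz}$, and put $\theta:=\sum_{r\in\Z}q^{r^2}$. As usual $(F|U_m)[n]=F[mn]$ and $(F|V_m)(z)=F(mz)$. In half-integral weight, $U_m$ and $V_m$ multiply the character by $\leg{4m}{\cdot}$, and twisting by a real Dirichlet character modulo $m$ preserves it. These operations introduce into the level only primes dividing $m$ (see \cite{Shimura}). Multiplication by $\theta$ takes weight $\lambda+\frac12$ and character $\psi$ to weight $\lambda+1$ and character $\psi\chi_{-4}^{\lambda+1}$. We fix embeddings of $\overline\Q$ in $\C$ and $\overline\Q_2$ and put $G:=\mathrm{Gal}(\overline\Q/\Q)$.

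Let $F$ be a holomorphic modular form with rational coefficients, of integral weight $\kappa\geq1$, even level $N$, and real character $\psi$. Write $F=\sum_\nu F_\nu$ as a sum of simultaneous eigenforms for the Hecke operators $T(p)$ with $p\nmid N$. Each eigenvalue system is given by the Frobenius traces of a semisimple representation $\rho_\nu:G\to\mathrm{GL}_2(\overline\Q_2)$, unramified outside $N$ (see \cite{DS}). All the $\rho_\nu$ have determinant $\det_F:=\psi\chi_{\mathrm{cyc}}^{\kappa-1}$, which takes values in $\Z_2^\times$. Define
\[
F\ev g:=\sum_\nu F_\nu[1]\tr\rho_\nu(g)\qquad(g\in G).
\]
This is a continuous class function, unramified outside $N$. If $\iota$ is a complex conjugation, then
\begin{equation}\label{eqn:values}
F\ev{\Frob_p}=F[p]\quad(p\nmid N),\qquad F\ev1=2F[1],\qquad F\ev\iota=0 .
\end{equation}
By Chebotarev's theorem, an identity or congruence between such functions holds everywhere once it holds at the Frobenius elements of all but finitely many primes. We use this without further comment.

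For $2\times2$ matrices, one has $\tr(g)\tr(h)=\tr(gh)+\det(h)\tr(gh^{-1})$. Moreover $\tr\mathrm{Sym}^e(g)$ equals $\sum_{0\leq i<e/2}\det(g)^i\tr(g^{e-2i})$, plus $\det(g)^{e/2}$ if $e$ is even. Hence for $(n,N)=1$ there are finitely many $g_i,h_i\in G$, independent of $F$, such that
\begin{equation}\label{eqn:general}
F[n]=\sum_{i\geq1}{\det}_F(h_i)F\ev{g_i}+1_\square(n)\,{\det}_F(h_0)F[1],
\end{equation}
where $1_\square$ is the indicator function of the squares. If $g$ and $h$ are any Frobenius elements at distinct primes $p$ and $p'$, then we may take
\begin{equation}\label{eqn:lists}
(g_i)=(gh,\,gh^{-1})\ \text{ for } n=pp',\qquad (g_i)=(gh^2,\,gh^{-2},\,g)\ \text{ for } n=pp'^2 .
\end{equation}

By linearity, $F\ev g$ is also defined for sums of forms of different weights and characters, and for forms with coefficients in a finite-dimensional $\Q_2$-vector space $V$. A \emph{lattice} is a finitely generated $\Z_2$-submodule which spans $V$.

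\begin{lemma}\label{lem:mixed}
Let $\Lambda\subset V$ be a lattice and $v\in\Lambda$. Let $F_1$ and $F_2$ be forms of level $N$ as above, each with its own weight and character, with coefficients in $V$ and $\Z$ respectively. Suppose that $F_2[p]$ is even for all but finitely many primes $p$ and that $F:=F_1-\frac12vF_2$ lies in $\Lambda[[q]]$. Then $F\ev g\in\Lambda$ for all $g$, and for $(n,N)=1$ there is $z_n\in\Z_2$ with
\[
F[n]\equiv\sum_{i\geq 1}F\ev{g_i}+1_\square(n)\big(F[1]+z_nF_2[1]v\big)\pmod{2\Lambda}.
\]
\end{lemma}

\begin{proof}
We have $F\ev g\in\Lambda$ and $F_2\ev g\in2\Z_2$ by \eqref{eqn:values}. Apply \eqref{eqn:general} to $F_1$ and $F_2$ and use $\det_{F_1}\equiv\det_{F_2}\equiv1\pmod 2$. One finds $z_n=\frac12(\det_{F_1}-\det_{F_2})(h_0)$.
\end{proof}

For an odd prime $\ell$, let $\chi:G\to\{\pm1\}$ be the character with $\chi(\Frob_p)=\leg p\ell$. In a decomposition group at $\ell$, we let $\tau$ denote any inertia element with $\chi(\tau)=-1$ and $\varphi$ any Frobenius element with $\chi(\varphi)=1$.

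\begin{proposition}\label{prop:exact}
Let $P$ be a holomorphic modular form with rational coefficients, of weight $\lambda+\frac12$, level $N$, and real character $\psi$. For a prime $\ell\nmid N$, put
\[
\gamma:=\psi(\ell)\leg{-1}{\ell}^\lambda\ell^\lambda,\qquad P^\sharp:=P|U_\ell+\gamma P|V_\ell .
\]
Then for all $g\in G$ with $\chi(g)=1$ we have
\begin{align}
(P^\sharp\theta)\ev g+(P^\sharp\theta)\ev{g\tau}&=2\big(P\cdot(\theta|V_\ell)\big)\ev{g\varphi},\label{eqn:exact1}\\
(P^\sharp\theta)\ev{\varphi\tau}&=(P^\sharp\theta)[\ell]-2\gamma P[1].\label{eqn:exact2}
\end{align}
\end{proposition}

\begin{proof}
The form $F:=(P|V_\ell)\theta$ has weight $\lambda+1$, level $N\ell$, and character $\chi\psi\chi_{-4}^{\lambda+1+(\ell-1)/2}$. Thus $\det_F(\tau)=-1$ and $\det_F(\varphi)=\gamma$. Since $\theta|U_\ell=\theta|V_\ell$, we have
\[
F|U_\ell=P\cdot(\theta|V_\ell),\qquad F|U_\ell^2+\gamma F=P^\sharp\theta .
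\]
The prime $\ell$ divides both the level and the conductor of the character exactly once. Therefore $U_\ell$ acts on each $F_\nu$ by a scalar $\alpha_\nu$, and on the decomposition group $\rho_\nu$ is a sum of two characters, one of which is unramified and sends $\varphi$ to $\alpha_\nu$. For cusp forms of weight at least $2$ this is local--global compatibility \cite{Carayol}, for weight one it is in \cite{DS}, and for Eisenstein series it is immediate. In a suitable basis we thus have
\[
\rho_\nu(\tau)=\diag(1,-1),\qquad\rho_\nu(\varphi)=\diag(\alpha_\nu,\gamma/\alpha_\nu).
\]
Put $e_i(g):=\sum_\nu F_\nu[1]\rho_\nu(g)_{ii}$ for $i=1,2$. Then
\[
(F|U_\ell^r)\ev g=e_1(g\varphi^r)+\gamma^re_2(g\varphi^{-r}).
\]
Since $F[n]=0$ whenever $\leg n\ell=-1$, we have $F\ev{g\tau}=0$ if $\chi(g)=1$. In other words, $e_1(g)=e_2(g)$ if $\chi(g)=1$. Hence both sides of \eqref{eqn:exact1} equal $2e_1(g\varphi^2)+2\gamma e_1(g)$. Furthermore
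\[
(P^\sharp\theta)\ev{\varphi\tau}=\sum_\nu F_\nu[1](\alpha_\nu^2+\gamma)(\alpha_\nu-\gamma/\alpha_\nu)=e_1(\varphi^3)-\gamma e_2(\varphi)=F[\ell^3]-\gamma F[\ell].
\]
This gives \eqref{eqn:exact2}, because $(P^\sharp\theta)[\ell]=F[\ell^3]+\gamma F[\ell]$ and $F[\ell]=P[1]$.
\end{proof}

\section{Traces of cycle integrals and quadratic residue symbols}\label{sec:graphs}

Fix $k$ with $d:=\dim S_{2k}>0$ and put $\eps:=(-1)^k$. By \cite{Kohnen80}, the plus space $\Splus$ has a basis with integral coefficients and is isomorphic to $S_{2k}$ as a Hecke module. For each normalized eigenform $f\in S_{2k}$, choose a corresponding eigenform $\widehat f=\sum c_f(n)q^n\in\Splus$ with real algebraic coefficients. We use the following results, in which $\delta$ is a fundamental discriminant with $\eps\delta>0$.
\begin{enumerate}
\item[(a)] There is $\kappa_f\in\R^\times$ with $\shin_\delta(f)=\kappa_fc_f(|\delta|)\widehat f$ for all $\delta$ \cite[Theorem 3]{Kohnen85}. In particular
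\begin{equation}\label{eqn:Kohnen}
\Tr_\delta(f;\delta\delta')=\kappa_f\,c_f(|\delta|)\,c_f(|\delta'|).
\end{equation}
\item[(b)] One has $c_f(|\delta|)\neq0$ if and only if $L(f\otimes\chi_\delta,k)\neq0$ \cite{KZ81}.
\item[(c)] Each class in $\Q_2^\times/\Q_2^{\times2}$ contains infinitely many $\delta$ with $L(f\otimes\chi_\delta,k)\neq0$. This follows from \cite[Theorem B]{FH}, since all these twists have root number $1$.
\item[(d)] For odd primes $\ell$, one has $f[\ell]\equiv1+\ell\pmod 8$ in the ring of algebraic integers \cite{Hatada}.
\end{enumerate}

Let $V$ be the $d$-dimensional space of $\Q$-linear maps from the rational forms in $\Splus$ to $\Q_2$, and let $c(n)\in V$ be the $n$th coefficient. For an odd prime $\ell$, the $\ell$th Hecke operator acts on $V$ by
\begin{equation}\label{eqn:Hecke}
T_\ell\,c(n)=c(\ell^2n)+\leg{\eps n}{\ell}\ell^{k-1}c(n)+\ell^{2k-1}c(n/\ell^2).
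\end{equation}
Let $\cO\subset\mathrm{End}(V)$ be the $\Z_2$-algebra generated by the operators
\[
X_\ell:=\tfrac14(T_\ell-1-\ell).
\]
They are simultaneously diagonalizable, and their eigenvalues are divisible by $2$ by (d). Hence $\cO$ is finite over $\Z_2$ and local, with maximal ideal $\fm$ generated by $2$ and the $X_\ell$, and $\cO/\fm=\F_2$. Note that $T_\ell\in2\cO$.

A \emph{type} is a pair $(j,b)$ with $j\in\{0,2,3\}$ and $b\in\{1,3,5,7\}$, such that $\eps2^jb$ is a fundamental discriminant and either $j=0$ or $b\in\{3,5\}$. Fix a type. Put $a(n):=c(2^jn)$ if $n\equiv b\pmod8$, and $a(n):=0$ otherwise. From now on $m$ is an odd squarefree positive integer with $\omega(m)$ prime factors, and expressions such as $m\ell p$ are understood to be odd and squarefree. Define
\[
v_m:=2^{-\omega(m)}a(m),\qquad L:=\sum_{m>1}\cO v_m .
\]
By (b) and (c), no $\widehat f$ is annihilated by $L$. Since $\cO$ separates the eigenforms, $L$ spans $V$. Our first goal is to show that it is a lattice.

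Consider the series
\[
P_m:=2^{-\omega(m)-1}\sum_{(n,2m)=1}a(mn)q^n,\qquad\Theta_m:=\sum_{\substack{r>0\\(r,2m)=1}}q^{r^2},\qquad H_m:=P_m-\tfrac12v_m\Theta_m .
\]
Here $P_m$ is a modular form of weight $k+\frac12$ and character $\leg{2^{j+2}m}{\cdot}$, while $\Theta_m$ has weight $\frac12$ and trivial character. Both levels divide a power of $2m$. For distinct primes $p,p'\nmid2m$, we have
\begin{equation}\label{eqn:Hcoeff}
H_m[1]=0,\quad H_m[p]=v_{mp},\quad H_m[pp']=2v_{mpp'},\quad H_m[pp'^2]=(T_{p'}\pm p'^{k-1})v_{mp}.
\end{equation}
Set $\Psi_m(g):=(H_m\theta)\ev g$. Since $\theta\equiv1\pmod2$, the coefficients of $\Theta_m\theta$ at non-squares are even, so that Lemma \ref{lem:mixed} applies to $H_m\theta$.

\begin{lemma}\label{lem:frobenian}
Suppose that a lattice $\Lambda$ contains $v_m$ and all $v_{mp}$. Then $H_m\in\Lambda[[q]]$ and $\Psi_m$ takes values in $\Lambda$. If $g$ and $h$ are Frobenius elements at distinct primes $p,p'\nmid2m$, then modulo $2\Lambda$
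\begin{gather*}
v_{mp}\equiv\Psi_m(g),\qquad H_m[pp']\equiv\Psi_m(gh)+\Psi_m(gh^{-1}),\\
H_m[pp'^2]\equiv\Psi_m(gh^2)+\Psi_m(gh^{-2})+\Psi_m(g).
\end{gather*}
\end{lemma}

\begin{proof}
Let $e\geq0$ be minimal such that the coefficients of $H_m$ lie in $\Lambda':=2^{-e}\Lambda$. Then $H_m\theta\equiv H_m\pmod{2\Lambda'}$. If $e>0$, then $\Lambda\subset2\Lambda'$, and so $\Psi_m\equiv0\pmod{2\Lambda'}$. Lemma \ref{lem:mixed} now shows that $H_m[n]\in2\Lambda'$ for $(n,2m)=1$. As the other coefficients of $H_m$ vanish, this contradicts the minimality of $e$. Thus $e=0$, and the congruences follow from \eqref{eqn:values}, Lemma \ref{lem:mixed}, and \eqref{eqn:lists}.
\end{proof}

\begin{lemma}\label{lem:ramified}
Let $\ell\nmid2m$ be prime, and suppose that a lattice $\Lambda$ contains $v_m$, all $v_{mp}$, and all $v_{m\ell p}$. Put $\zeta:=1$ if $\ell\equiv1\pmod4$ and $\leg{2^jm}{\ell}=-1$, and $\zeta:=0$ otherwise. Then for all $g\in G$ we have, modulo $2\Lambda$,
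\begin{align}
\Psi_{m\ell}(g)+\Psi_{m\ell}(g\tau)&\equiv\Psi_m(g\varphi),\label{eqn:flip}\\
\Psi_{m\ell}(\varphi\tau)&\equiv(X_\ell+\zeta)v_m .\label{eqn:twin}
\end{align}
\end{lemma}

\begin{proof}
We drop the subscript from $P_m$, $\Theta_m$, $H_m$, and $v_m$. The constant of Proposition \ref{prop:exact} is $1$ for $\Theta$. For $P$ it is $\gamma=\eta\ell^k$, where $\eta:=\leg{\eps2^jm}{\ell}$. Put
\[
K:=P^\sharp-\tfrac12v\Theta^\sharp=H|U_\ell+\gamma H|V_\ell+\tfrac12(\gamma-1)v\,\Theta|V_\ell\in\Lambda[[q]].
\]
We first determine $K$ modulo $2\Lambda$. On $P\theta$ and $\Theta\theta$, the integral weight Hecke operator $T(\ell)$ acts as $U_\ell+\leg{-1}\ell\gamma V_\ell$ and $U_\ell+\leg{-1}\ell V_\ell$ respectively. Hence
\[
F:=(P\theta)|T(\ell)-\tfrac12v\,(\Theta\theta)|T(\ell)\equiv K\pmod{2\Lambda}.
\]
We have $K[1]=v_{m\ell}$, and $K[p]=2v_{m\ell p}$ for $p\nmid 2m\ell$, so $F\ev g\in2\Lambda$ for all $g$. The coefficients of $(\Theta\theta)|T(\ell)$ at $1$ and at primes $p\neq\ell$ are even, and the level of $F$ divides a power of $2m$. Lemma \ref{lem:mixed} therefore gives $K[n]\equiv1_\square(n)v_{m\ell}$ for $(n,2m)=1$. This means that $K\equiv v_{m\ell}\Theta\pmod{2\Lambda}$, whence
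\begin{equation}\label{eqn:mod4}
K\theta\equiv K+v_{m\ell}\Theta\cdot(\theta-1)\pmod{4\Lambda}.
\end{equation}
Comparing coefficients at primes, we obtain
\begin{equation}\label{eqn:Kg}
(K\theta)\ev g\equiv2\Psi_{m\ell}(g)+v_{m\ell}(\Theta\theta)\ev g\pmod{4\Lambda}.
\end{equation}
The last term lies in $2\Lambda$ and is unramified at $\ell$. Also $(H\cdot(\theta|V_\ell))\ev g\equiv\Psi_m(g)\pmod{2\Lambda}$. Thus \eqref{eqn:exact1} yields \eqref{eqn:flip} when $\chi(g)=1$. The other case follows on replacing $(g,\tau)$ by $(g\tau,\tau^{-1})$, since $\Psi_m$ is unramified at $\ell$.

Next, \eqref{eqn:exact2} gives $(K\theta)\ev{\varphi\tau}=(K\theta)[\ell]-(\gamma-1)v$, and \eqref{eqn:Hecke} gives
\[
K[\ell]=\tfrac12(T_\ell-\eta\ell^{k-1}+\gamma)v-v .
\]
Insert \eqref{eqn:mod4} and \eqref{eqn:Kg}, and cancel $v_{m\ell}(\Theta\theta)\ev{\varphi\tau}=v_{m\ell}(\Theta\theta)[\ell]$. The result is
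\[
\Psi_{m\ell}(\varphi\tau)\equiv\tfrac14\left(T_\ell-\eta\ell^{k-1}(\ell+1)\right)v=X_\ell v+\tfrac14(\ell+1)(1-\eta\ell^{k-1})v\pmod{2\Lambda}.
\]
The integer $\frac14(\ell+1)(1-\eta\ell^{k-1})$ has the parity of $\zeta$.
\end{proof}

\begin{proposition}\label{prop:lattice}
The module $L$ is a lattice.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the largest quotient of $G$ which is unramified at all odd primes and has exponent dividing $4$. It is a pro-$2$ group with Frattini quotient $\mathrm{Gal}(\Q(\sqrt{-1},\sqrt2)/\Q)$, so it has two generators. Hence it is finite, by Burnside's theorem on two-generator groups of exponent $4$.

Let $L_r$ be the $\cO$-module generated by the $v_m$ with $1\leq\omega(m)\leq r$. It is a lattice for large $r$. By Nakayama's lemma it suffices to show, for large $r$, that $L_r$ equals $M:=L_{r-1}+2L_r$. We apply the last two lemmas with $\Lambda=L_r$.

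Let $\omega(n)=r-1$. For $\ell\mid n$ the function $\Psi_{n/\ell}$ takes values in $M$. The possible elements $\tau$ generate the inertia groups at $\ell$, so by \eqref{eqn:flip} the function $\Psi_n$ modulo $M$ is unramified at all odd primes. By \eqref{eqn:Hcoeff} we have $H_n[pp'^2]\equiv v_{np}\pmod{2L_r}$, so Lemma \ref{lem:frobenian} gives $\Psi_n(gh^2)\equiv\Psi_n(gh^{-2})$ for all $g,h\in G$. Hence $\Psi_n$ modulo $M$ is a class function on $\Gamma$.

If $r>|\Gamma|$, then every odd squarefree integer with $r$ prime factors has the form $m\ell p$, where $\ell$ and $p$ have conjugate Frobenius elements in $\Gamma$. By \eqref{eqn:twin},
\[
v_{m\ell p}\equiv\Psi_{m\ell}(\Frob_p)\equiv\Psi_{m\ell}(\varphi\tau)\equiv(X_\ell+\zeta)v_m\equiv0\pmod M.\qedhere
\]
\end{proof}

As in \cite{BT, Wang}, we record residue symbols in graphs. A \emph{graph} consists of a finite non-empty set of vertices $i$, each with a \emph{label} in $(\Z/8\Z)^\times$, and of elements $w_{il}\in\F_2$ for $i\neq l$ satisfying
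\[
w_{il}+w_{li}=s_is_l .
\]
Here $s_i,x_i\in\F_2$ are defined by the label: $s_i=1$ exactly for the labels $3,7$, and $x_i=1$ exactly for the labels $3,5$. The \emph{total label} is the product of the labels. The graph of $m=p_1\cdots p_n$ has labels $p_i\bmod 8$ and $(-1)^{w_{il}}=\leg{p_l}{p_i}$. By Dirichlet's theorem every graph arises in this way.

The \emph{flip} $\cG^{il}$ of a graph $\cG$ is obtained by adding $1$ to $w_{il}$ and $w_{li}$. The \emph{contraction} $\cG/il$ is obtained by replacing $i$ and $l$ with one vertex $*$, whose label is the product of their labels, and putting $w_{*h}:=w_{ih}+w_{lh}$ and $w_{h*}:=w_{hi}+w_{hl}$.

\begin{proposition}\label{prop:rules}
For $m>1$, the class of $v_m$ in $L/2L$ depends only on the graph $\cG$ of $m$. Denoting it by $v(\cG)$, we have the following rules.
\begin{enumerate}
\item If a vertex $i$ has label $\pm1$ and $w_{il}=0$ for all $l\neq i$, then $v(\cG)=0$.
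\item If $\cG$ has at least three vertices or $b\neq1$, then $v(\cG)+v(\cG^{il})=v(\cG/il)$.
\item If $m>1$, $p\equiv\ell\pmod{8m}$, and $\leg p\ell=-1$, then $v_{m\ell p}\equiv(X_\ell+\zeta)v_m\pmod{2L}$.
\end{enumerate}
\end{proposition}

\begin{proof}
All congruences are modulo $2L$. Suppose first that $m>1$ or $b\neq1$. Then $v_m\in L$, and Lemmas \ref{lem:frobenian} and \ref{lem:ramified} apply with $\Lambda=L$. Since $H_m[pp']\in2L$, we get $\Psi_m(gh)\equiv\Psi_m(gh^{-1})$ for all $g,h$. Thus $\Psi_m$ modulo $2L$ factors through the Galois group of
\[
E_m:=\Q\big(\sqrt{-1},\sqrt2,\sqrt r:\ r\mid m\big),
\]
and the class of $v_{mp}$ depends only on $p\bmod 8$ and the symbols $\leg rp$ for $r\mid m$. If $p$ is a vertex as in (1), then $\Frob_p$ acts on $E_m$ as $1$ or as $\iota$, so $v_{mp}\equiv0$ by \eqref{eqn:values}. Rule (2) for the graph of $m\ell p$ is \eqref{eqn:flip} with $g=\Frob_p$. In the situation of (3), $\Frob_p$ and $\varphi\tau$ agree on $E_{m\ell}$, so (3) is \eqref{eqn:twin}.

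Now suppose that $m=b=1$, so that $j=0$ and $k$ is even. We claim that $v_p\equiv0$ for all $p\equiv1\pmod 8$. As $v_p=0$ for the other primes, this settles the graphs with one vertex. We use a device from \cite{Jin}. For large $A$, the operator $\DD-\frac\kappa{12}2^AE_2(2^Az)$, where $E_2=1-24\sum\sigma_1(n)q^n$, takes modular forms of weight $\kappa$ and level $2^A$ to modular forms of weight $\kappa+2$. Apply $k/2$ such operators to $\Theta_1$, discard the terms of even index, and divide by the first coefficient. This gives a form $\Theta'$ with the weight and character of $P_1$ and with $2$-power level, such that $\Theta'[1]=1$ and $\Theta'[n]\in2^{A-3}\Z_2$ for non-square $n$. For large $A$, the modular form $H':=P_1-\frac12v_1\Theta'$ satisfies $H'[1]=0$, $H'[p]\equiv v_p$, and $H'[pp']\equiv0$. The proof of Lemma \ref{lem:frobenian} applies to $H'$, with $F_2=0$ in Lemma \ref{lem:mixed}. As above, $(H'\theta)\ev g$ modulo $2L$ factors through the Galois group of $\Q(\sqrt{-1},\sqrt2)$ and vanishes at $g=1$. This proves the claim.

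We have shown that $v_m$ modulo $2L$ is unchanged when one prime factor of $m$ is replaced in a way that preserves the graph. Let $m=p_1\cdots p_n$ and $m'=p_1'\cdots p_n'$ have the same graph. After such replacements we may assume that $(m,m')=1$. By Dirichlet's theorem there is a single new prime which can replace $p_1$ in $m$ and $p_1'$ in $m'$. Treating the other indices in turn in the same way makes $m$ and $m'$ equal. Hence $v_m\equiv v_{m'}$.
\end{proof}

We draw two consequences, one for each factor of $D$. Let $W=(w_{il})$ be the R\'edei matrix of a graph $\cG$, with diagonal entries $w_{ii}:=\sum_{l\neq i}w_{il}$. Write $\one$ for the vector all of whose entries are $1$. Since $W\one=0$, we may define
\[
R(\cG;t):=t^{-1}\det\big(W+t\diag(x)\big)\in\F_2[t].
\]
Put $A_j(\cG):=R(\cG;t_j)$, where $t_0=t_2=0$ and $t_3=1$. We use the same notation for an integer and its graph.

\begin{proposition}\label{prop:large}
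Suppose that $b\in\{3,5\}$. Then $v_b(\widehat f)\neq0$ for every eigenform $f$. If $m\equiv b\pmod 8$ and $A_j(m)=1$, then $v_m\in\cO^\times v_b$.
\end{proposition}

\begin{proof}
We show that $v_m\equiv A_j(m)v_b\pmod{\fm L}$ for all $m\equiv b\pmod8$. Nakayama's lemma then gives $L=\cO v_b$, and both assertions follow.

We first check that $A_j$ obeys the three rules, with $X_\ell$ replaced by $0$. In (1), the matrix $W+t\diag(x)$ has a zero row. For (2), we argue as in \cite[Section 2.3]{Wang}. A flip adds $1$ to the four entries indexed by $\{i,l\}$. After we add row $i$ to row $l$ and column $i$ to column $l$, it changes only the entry $(i,i)$, and the complementary submatrix is the matrix of $\cG/il$. In (3), add the row and column of $\ell$ to those of $p$ and expand along the latter. This gives
\[
R(m\ell p;t)=y(y+s_\ell)R(m;t),\qquad y:=tx_\ell+\sum_{r\mid m}w_{\ell r},
\]
where $r$ runs over primes. For $t=t_j$ we have $(-1)^y=\leg{2^jm}\ell$, so $y(y+s_\ell)=\zeta$.

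We now use induction on $\omega(m)$. A prime $m\equiv b$ has the same graph as $b$, and $A_j(b)=1$. If $\omega(m)\geq2$, then by (2) and the induction hypothesis, $v_m-A_j(m)v_b$ modulo $\fm L$ is invariant under flips, so it depends only on the labels. If one label is $\pm1$, it vanishes by (1). Otherwise all labels are $3$ or $5$, and their number is odd because their product is $b$. Then two of them agree, and we conclude by (3) and the induction hypothesis.
\end{proof}

A \emph{pattern} is any graph other than the single vertex with label $1$. An \emph{extension} of a pattern $\cP$ is a graph obtained by choosing a vertex $i$ of $\cP$ and adding any number of \emph{leaves}. These are vertices $u$ of label $1$ with $w_{ui}=1$ and $w_{ul}=0$ for all other vertices $l$.

\begin{proposition}\label{prop:small}
Suppose that $j=0$, and consider patterns of total label $b$.
\begin{enumerate}
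\item If $\cG$ is an extension of $\cP$, then $v(\cG)=v(\cP)$.
\item The $v(\cP)$, for the patterns with at most two vertices, generate $L/2L$ over $\cO$.
\item There are patterns $\cP_1,\dots,\cP_d$ with the following property. If $y_i\in L$ reduces to $v(\cP_i)$ and $u_i\in\cO^\times$ for each $i$, then $u_1y_1,\dots,u_dy_d$ is a $\Z_2$-basis of $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Flipping the pair which joins a leaf to $\cP$ gives a graph of value $0$ by rule (1), and contracting this pair deletes the leaf. Now apply rule (2).

(2) Let $\cG$ have at least three vertices. Modulo the $\cO$-span of the values of smaller graphs, $v(\cG)$ depends only on the labels, by rule (2). Either one label is $\pm1$ or two labels agree, so $v(\cG)$ lies in this span by rule (1) or rule (3). The single vertex with label $1$ has value $0$.

(3) Let $\Sigma\subset L/2L$ be the set of all values $v(\cG)$. We claim that it is stable under each $X_\ell$. The class of $X_\ell$ in $\cO/2\cO$ depends only on the Frobenius class of $\ell$ in a finite Galois extension which is unramified at odd primes. For $m>1$ this field does not contain $\sqrt m$. Hence there is a prime $\ell'\nmid 2m$ with $X_{\ell'}\equiv X_\ell\pmod{2\cO}$ and $\leg m{\ell'}=1$. Rule (3) now shows that the class of $X_\ell v_m$ lies in $\Sigma$.

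Let $\mathrm{Fil}^r$ be the image of $\fm^rL$ in $L/2L$, which vanishes for large $r$. By the claim, $\mathrm{Fil}^r$ is spanned over $\F_2$ by $\Sigma\cap\mathrm{Fil}^r$. We can therefore choose a basis $v(\cP_1),\dots,v(\cP_d)$ of $L/2L$ which contains a basis of each $\mathrm{Fil}^r$. The $\cP_i$ are patterns since their values are non-zero. Units of $\cO$ act trivially on each $\mathrm{Fil}^r/\mathrm{Fil}^{r+1}$, so the $u_iy_i$ also reduce to a basis of $L/2L$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

It remains to find factorizations of $D$ to which Propositions \ref{prop:large} and \ref{prop:small} apply at the same time. Let $\cP$ be a pattern of total label $b_0$ and let $j\in\{0,2,3\}$. We call a graph \emph{$(\cP,j)$-exceptional} if its total label is $3b_0$ or $5b_0$, but its vertices cannot be split into two parts such that the first induces an extension of $\cP$ and the second induces a graph with $A_j=1$. In a \emph{random graph} on $n$ vertices, the labels and the $w_{il}$ with $i<l$ are independent and uniformly distributed.

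\begin{proposition}\label{prop:random}
The probability that a random graph on $n$ vertices is $(\cP,j)$-exceptional tends to $0$ as $n\to\infty$.
\end{proposition}

The idea is to move leaves from the first part to the second. We begin by computing the effect of this on $A_j$.

\begin{lemma}\label{lem:border}
Let $\cH$ be a graph of total label $3$ or $5$, with R\'edei matrix $W$ and column vectors $s$ and $x$. Put $\sigma:=\one\cdot s$ and
\[
B:=W+t_j\diag(x)+x\big((\sigma+1)s+t_jx\big)^T .
\]
Form $\cH'$ by adding vertices $u_0,\dots,u_r$ of label $1$, with $w=0$ between any two of them, and let $a_i:=(w_{u_il})_{l\in\cH}$. If $\one\cdot a_i=1$ for $1\leq i\leq r$, then
\[
A_j(\cH')=\det\Big(B+\diag(a_0+\dots+a_r)+\sum_{i=1}^ra_ia_i^T\Big).
\]
\end{lemma}

\begin{proof}
Put $M:=W+\diag(a_0+\dots+a_r)+\sum_{i=1}^ra_ia_i^T$. Then $M\one=a_0$. Since $M+M^T=ss^T+\diag(s)$, we also have $M^T\one=a_0+(\sigma+1)s$. The diagonal entries at $u_1,\dots,u_r$ equal $1$, and eliminating these vertices gives
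\[
tR(\cH';t)=\det\begin{pmatrix}M+t\diag(x)&a_0\\a_0^T&\one\cdot a_0\end{pmatrix}
=\det\begin{pmatrix}M+t\diag(x)&tx\\(\sigma+1)s^T+tx^T&t\end{pmatrix}.
\]
In the second step we added all other columns to the last column, then all other rows to the last row, and used $\one\cdot x=1$. Now divide the last column by $t$, eliminate the last vertex, and put $t=t_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:random}]
Fix positive integers $\rho$ and $S$, and fix an extension $\cP^+$ of $\cP$ with $S(\rho+1)$ leaves, divided into $S$ groups of $\rho+1$. Let $Y$ be a fixed ordered set of $|\cP^+|$ vertices. We first bound the probability of being exceptional, given that $Y$ induces $\cP^+$. Let $\cH$ be the graph on the remaining vertices. We also condition on its labels. We may assume that their product is $3$ or $5$ and, at a cost of $o(1)$, that at least $n/5$ of them equal $1$.

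With $B$ as in Lemma \ref{lem:border}, call a vector $y$ \emph{good} if $N:=B+\diag(y)$ has corank at most $\rho$ and
\begin{equation}\label{eqn:good}
\one\notin\ker N+\ker N^T .
\end{equation}
For random $\cH$ and uniform $y$, the matrix $N$ is a fixed matrix plus a uniformly distributed symmetric matrix. So $Nz$ is uniform for each $z\neq0$, the expected size of $\ker N$ is less than $2$, and the corank exceeds $\rho$ with probability at most $2^{-\rho}$. If \eqref{eqn:good} fails, then $N^T\one=(N+N^T)z$ for some $z$. The rows of $N+N^T=B+B^T$ at vertices of label $1$ vanish, whereas $N^T\one=B^T\one+y$ is uniform. Hence \eqref{eqn:good} fails with probability at most $2^{-n/5}$. By Markov's inequality, with probability at least $1-2^{1-\rho}-o(1)$ the graph $\cH$ is such that at least half of all $y$ are good.

Fix such an $\cH$. There is $r\leq\rho$ such that a proportion of at least $1/(2\rho+2)$ of all $y$ are good with corank exactly $r$. Take $r+1$ leaves from one group, and let $a_0,\dots,a_r$ be their vectors as in Lemma \ref{lem:border}. Then $y:=a_0+\dots+a_r$ and $a_1,\dots,a_r$ are independent and uniform.

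Suppose that a singular matrix $N$ satisfies \eqref{eqn:good}, and choose non-zero $z\in\ker N$ and $z'\in\ker N^T$. Since $z+z'\neq\one$, the equations
\[
a\cdot z=a\cdot z'=a\cdot\one=1
\]
are consistent, so a uniform $a$ satisfies them with probability at least $\frac18$. For such an $a$, multiplying by $z'$ shows that $\ker(N+aa^T)=\ker N\cap a^\perp$, and the same holds for the transpose. Thus the corank drops by one and \eqref{eqn:good} is preserved. Applying this to $a_1,\dots,a_r$ in turn and using Lemma \ref{lem:border}, we find that adding these $r+1$ leaves to $\cH$ gives a graph with $A_j=1$ with probability at least
\[
\beta:=8^{-\rho}/(2\rho+2).
\]
What remains of $Y$ still induces an extension of $\cP$. Given $\cH$, the $S$ groups are independent. So the conditional probability of being exceptional is at most $2^{1-\rho}+(1-\beta)^S+o(1)$.

Let $\pi>0$ be the probability that $Y$ induces $\cP^+$. For $T>0$, take $\lceil T/\pi\rceil$ disjoint sets $Y$. The probability that none of them induces $\cP^+$ is at most $e^{-T}$. Summing the bound above over these sets, we see that the probability of being exceptional is at most
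\[
e^{-T}+(T+1)\left(2^{1-\rho}+(1-\beta)^S\right)+o(1).
\]
Let $n$, $S$, $\rho$, and $T$ tend to infinity in this order.
\end{proof}

To pass from graphs to integers, we use the following result of Wang \cite[Lemma 2.4]{Wang}. Statements of this kind go back to Smith \cite{Smith}.

\begin{lemma}\label{lem:transfer}
For each $n$, let $\mathcal E_n$ be a property of graphs on $n$ vertices which is invariant under permutations of the vertices, and let $\pi_n$ be its probability for a random graph. Then
\[
\sum_{\substack{1<m\leq X\\m\text{ odd and squarefree}}}\left(1_{\mathcal E_{\omega(m)}}(m)-\pi_{\omega(m)}\right)=o(X).
\]
\end{lemma}

Integers with a bounded number of prime factors have density zero. Hence Proposition \ref{prop:random} and Lemma \ref{lem:transfer} show that, for each pair $(\cP,j)$, the integers with a $(\cP,j)$-exceptional graph have density zero.

Write a positive fundamental discriminant as $D=2^jn$ with $n$ odd. There is a unique $b_0\in\{1,3,5,7\}$ with
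\begin{equation}\label{eqn:b0}
b_0\equiv\eps\pmod4\qquad\text{and}\qquad nb_0\equiv b\pmod 8\ \text{ for some }b\in\{3,5\}.
\end{equation}
Both $(0,b_0)$ and $(j,b)$ are types. If $\cP$ has total label $b_0$ and the graph of $n$ is not $(\cP,j)$-exceptional, then $n$ has a divisor $m$ such that
\begin{equation}\label{eqn:split}
\text{the graph of $m$ is an extension of $\cP$}\qquad\text{and}\qquad A_j(n/m)=1 .
\end{equation}
In this case $\delta=\eps m$ and $\delta'=\eps D/m$ are fundamental discriminants with product $D$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $d>0$, and we may fix $j$ and $n\bmod8$, hence also $b_0$ and $b$. Write $v_m$ and $L$ for the objects of type $(0,b_0)$, and $v_m'$ for those of type $(j,b)$. Choose $\cP_1,\dots,\cP_d$ as in Proposition \ref{prop:small} (3). For almost all $D$ there are divisors $m_1,\dots,m_d$ of $n$ which satisfy \eqref{eqn:split} for these patterns.

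By Proposition \ref{prop:large}, we have $v'_{n/m_i}=u_iv_b'$ with $u_i\in\cO^\times$. Since $u_i$ acts on each eigenform by a scalar,
\[
c_f(m_i)\,c_f(D/m_i)=2^{\omega(n)}\,v_b'(\widehat f)\,(u_iv_{m_i})(\widehat f)
\]
for each normalized eigenform $f$. Here $v_b'(\widehat f)\neq0$, and the $u_iv_{m_i}$ form a basis of $L$ by Proposition \ref{prop:small} (1) and (3). So the $d\times d$ matrix of algebraic numbers $\big(c_f(m_i)c_f(D/m_i)\big)_{i,f}$ is non-singular. By \eqref{eqn:Kohnen}, the functionals $\Tr_{\eps m_i}(\,\cdot\,;D)$ form a basis of the dual of $S_{2k}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Up to non-zero constants, the Petersson products of a cusp form with the series in (1) are its cycle integrals of discriminant $D$ \cite{Katok, KZ84}. This gives (1). Part (2) follows from \eqref{eqn:BGK}, because $\cM$ is weakly holomorphic exactly when $\xi_{2-2k}(\cM)=0$.

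For (3), use Maass--Poincar\'e series to match the principal part of $f$, and write $f=f_0+\DD^{2k-1}(\cM)$ with $f_0\in S_{2k}$ and $\cM\in\Hcusp$. Let $f_1$ be obtained from $\xi_{2-2k}(\cM)$ by conjugating its coefficients. Since the $\kappa_f$ and $c_f(n)$ in (a) are real, \eqref{eqn:BGK} shows that $f$ has the same Shintani lifts as the cusp form $f_0-\frac{(2k-2)!}{(4\pi)^{2k-1}}f_1$. (Identity \eqref{eqn:BGK} is proved in \cite{BGK} for square discriminants as well.) This cusp form vanishes by Theorem \ref{thm:main}.
\end{proof}

\section{Proof of Theorem \ref{thm:uniform}}\label{sec:uniform}

The patterns used above depend on the weight. For a single eigenform it is enough to generate $L$ as a Hecke module, and finitely many patterns do this in all weights at once.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Discard those $D=2^jn$ for which $n=1$, or for which the graph of $n$ is $(\cP,j)$-exceptional for some pattern $\cP$ with at most two vertices. They form a set of density zero, whose definition does not involve $k$.

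Let $D$ be any other positive fundamental discriminant and let $f\in S_{2k}$ be a normalized eigenform. Define $b_0$ and $b$ by \eqref{eqn:b0}. For each pattern of total label $b_0$ with at most two vertices, choose $m\mid n$ as in \eqref{eqn:split}. By Proposition \ref{prop:small} (1) and (2) and Nakayama's lemma, the resulting $v_m$ generate the lattice of type $(0,b_0)$ over $\cO$. Since this lattice does not annihilate $\widehat f$, one of these $m$ satisfies $c_f(m)\neq0$. Proposition \ref{prop:large}, applied to the type $(j,b)$, gives $c_f(D/m)\neq0$.

Put $\delta:=\eps m$ and $\delta':=\eps D/m$. Both central values are non-zero by (b), and $\Tr_\delta(f;D)\neq0$ by \eqref{eqn:Kohnen}. Hence some cycle integral of discriminant $D$ is non-zero.
\end{proof}

\end{document}
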